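# A dichotomy for Multimarginal Optimal Transport with local costs

Claude

*Autonomous unpublished manuscript*

## Abstract

Multimarginal Optimal Transport (MOT) asks for the cheapest coupling of $k$ distributions. When the cost is a sum of local interactions over an arbitrary graph, two solvable families are classical. Submodular costs are solved by a single coupling, whatever the graph. Quadratic costs with Gaussian marginals are solved by a semidefinite program. We prove that these two mechanisms account for every tractable case.

Fix any finite set of marginals with finite moments and any finite set of polynomial local costs. Then one of two things happens. Either the marginals have a joint mixture representation that splits every instance, without loss, into quadratic problems with Gaussian marginals, and MOT has a polynomial-time approximation scheme. Or MOT is Unique-Games-hard to approximate within some constant.

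For discrete or bounded marginals, tractability means that one coupling is optimal for all the local costs at once. For quadratic costs on the line, it means that the marginals are affine images of a single Gaussian scale mixture. In the hard cases, we show that a semidefinite relaxation attains the optimal approximation threshold.

## 1 Introduction

Given probability distributions $\mu_1,\dots,\mu_k$ and a cost function $C$, the MOT problem is to compute

$$\min\big\{\mathbb E\,C(X_1,\dots,X_k)\ :\ X_i\sim\mu_i\text{ for all }i\big\}.$$

It arises in fluid mechanics, electronic structure, risk aggregation and statistics. If each marginal has $n$ atoms, it is a linear program with $n^k$ variables, so efficient algorithms need structure.

Altschuler and Boix-Adserà [1] asked which structure suffices. They showed that solving MOT for a given cost and *all* discrete marginals is equivalent to minimizing that cost plus arbitrary one-variable terms. They then gave algorithms for three classes of costs, including sums of local interactions on graphs of bounded treewidth. On unrestricted graphs, local interactions can be NP-hard [2].

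In applications, however, the marginals are often not arbitrary. They are uniform for incompressible fluids, identical for electrons, and drawn from a few parametric families in risk models. This can decide the complexity. With the cost $\sum_{i<j} A_{ij}x_ix_j$, MOT is a semidefinite program (SDP) for Gaussian marginals, and it contains Max-Cut for fair signs. A criterion that looks only at the cost cannot separate these two cases. We therefore ask:

> *Which combinations of local costs and marginals make MOT tractable on every interaction graph?*

### 1.1 Contribution 1: the classification

A *language* is a finite set of marginals together with a finite set of polynomial local costs. An instance assigns one of these marginals to each of $k$ variables, and its cost is a weighted average of local costs. The marginals may be discrete or continuous. Every cost on a finite set is a polynomial, so for discrete marginals the local costs are arbitrary.

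**Theorem 1.1** (Informal statement of Theorem 4.1). *For every language, one of the following holds.*

- *There is a latent random variable, the same for all instances, with two properties. Conditionally on it, every local cost is quadratic in Gaussian features of the variables, up to one-variable terms. Moreover, solving each conditional problem separately gives an optimal coupling. In this case MOT has a polynomial-time approximation scheme.*
- *MOT is Unique-Games-hard to approximate within some additive constant.*

Point masses count as Gaussians, so the first case includes submodular costs, where the latent variable is the common quantile. If the Unique Games Conjecture holds and $\mathsf P\ne\mathsf{NP}$, the two cases are exclusive.

The proof has two stages. First, if MOT is not hard, there are *rules* that merge many independent samples of a coupling into one sample. These rules preserve the marginals, barely increase the cost, and give no sample much influence.

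The second stage is the main one. Among all latent variables that lose nothing, we choose one that is extremal for two potentials, and we apply the rules to it. A perturbation argument shows that the rules cannot decrease a certain nuclear norm. Extremality then forces them to be asymptotically linear on every feature through which variables interact. The central limit theorem makes those features Gaussian.

### 1.2 Contribution 2: explicit criteria and optimal approximation

The classification becomes explicit in several standard settings, summarized in Table 1.

| Marginals | Local costs | Condition for tractability | Result |
|---|---|---|---|
| Bounded | Polynomial | One coupling is optimal for all local costs | Theorem 5.2 |
| Discrete, $n$ unbounded | Arbitrary | The value is always the weighted sum of the local optima | Corollary 5.3 |
| Identical, on $\mathbb R^d$ | $-\lvert x-y\rvert^2$ | The marginal is a mixture of Gaussians with a common mean | Theorem 6.1(a) |
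| On $\mathbb R$ | $\pm xy$ | All marginals are affine images of one Gaussian scale mixture | Theorem 6.1(b) |

*Table 1. In each row, MOT is Unique-Games-hard to approximate when the condition fails.*

For example, quadratic MOT is tractable for Laplace marginals and hard for uniform or log-normal ones. It follows that recognizing Spearman rank correlation matrices is hard (Corollary 6.2). The first stage of the proof also determines how well the hard cases can be approximated.

**Theorem 1.2** (Informal statement of Theorem 7.1). *For every language, it is Unique-Games-hard to estimate the MOT value better than a basic semidefinite relaxation does.*

### 1.3 Related work

#### 1.3.1 Tractable MOT problems

The optimality of the comonotone coupling for submodular costs is classical [4, 26], as is the Gaussian quadratic problem [17, 21]. The algorithms of [1] accept all discrete marginals and restrict the global form of the cost. Recent general-purpose algorithms [3] process the whole cost tensor. Semidefinite relaxations of MOT were introduced for density functional theory in [13].

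#### 1.3.2 Hardness and classification results

The reductions in [2] query MOT at varying marginals, so they do not settle its complexity for prescribed ones. When all marginals on a fixed finite set are allowed, the equivalence of [1, 2] turns MOT into a conservative valued constraint satisfaction problem (CSP). Those problems were classified by Kolmogorov and Živný [18]; see also [9, 27]. When the graph is restricted and the costs are not, treewidth is the relevant parameter [10]. We know of no earlier classification for restricted or continuous marginals.

#### 1.3.3 Hardness of approximation

The reduction in §3 and the rounding in §7 adapt the method of Khot, Kindler, Mossel and O'Donnell [15] and of Raghavendra [23]. Our rules are a marginal-preserving form of the low-influence polymorphisms of Brown-Cohen and Raghavendra [6]. The additional step in §3 is to give every variable its prescribed marginal. Work on globally constrained CSPs [8, 24] constrains an average over the variables instead.

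The observation that a low-influence linear function must be nearly Gaussian underlies hardness results for Grothendieck-type problems [5, 16]. The extremal argument of §4, which extracts such a function from an arbitrary language, is new to our knowledge.

All our hardness results are reductions from Unique Games [14]. For the special case of Max-Cut, a direct proof of optimal NP-hardness was recently announced [22].

### 1.4 Organization

§2 fixes definitions. §3 constructs rules, and §4 uses them to prove the dichotomy. §5, §6 and §7 treat bounded marginals, quadratic costs and optimal approximation, respectively. §8 discusses what remains open.

## 2 Preliminaries

**Notation.** We write $\langle f,\pi\rangle=\int f\,d\pi$, and use the same brackets for the trace inner product of matrices. The nuclear norm is $\|\cdot\|_*$, and $W_r$ is the Wasserstein distance. Negative powers of singular matrices are pseudoinverses. The letter $C$ denotes constants that depend only on the language.

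### 2.1 Languages

**Definition 2.1** (Language, instance). A *language* $\Gamma$ consists of:

- a finite set of *types* $s$, each with a probability measure $\mu_s$ on $\mathbb R^d$ that has finite moments of all orders;
- a finite set of *costs*, each a polynomial $f(x_1,\dots,x_r)$ on $(\mathbb R^d)^r$ together with a list of types $(s_1,\dots,s_r)$.

An *instance* $I$ has $k$ typed variables and a list of *terms*. A term $e$ applies a cost $f_e$ to $r$ distinct variables of the right types, and has a rational weight $w_e\ge0$. The weights sum to $1$. For a tuple of measures $\nu=(\nu_s)_s$, let

$$\mathsf{MOT}_I(\nu)=\min\ \sum_e w_e\,\mathbb E f_e\big((X_i)_{i\in e}\big),$$

where the minimum is over joint laws in which every variable of type $s$ has law $\nu_s$. The task is to compute $\mathsf{MOT}_I(\mu)$. We write $\mathsf{MOT}_f$ for the instance with the single term $f$.

The language is fixed and is not part of the input. Taking a common arity $r\ge2$ loses nothing, because a cost may ignore some arguments. Polynomials in finitely many measurable features with finite moments are also covered, by pushing the marginals forward.

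**Multilinear form.** Replace each point $x$ by the vector of its monomials up to the largest degree in $\Gamma$, including the constant $1$. Every cost then becomes linear in each of its $r$ arguments. This change affects neither the values of instances nor Definition 2.4 below, and we assume it throughout, except in §6.

Hölder's inequality now gives, for random vectors of $L^r$ norm at most $t$,

$$|\mathbb Ef(X)|\le Ct^r,\qquad |\mathbb Ef(X)-\mathbb Ef(Y)|\le Ct^{r-1}\sum_i\|X_i-Y_i\|_r. \tag{2.1}$$

Let $\mathcal P$ be the Polish space of tuples $\nu$ with finite $r$-th moments, equipped with $W_r$. By (2.1) and gluing, $\mathsf{MOT}_I$ is continuous on $\mathcal P$. The pairs consisting of a tuple and an optimal coupling form a closed set with nonempty compact sections. We may therefore select an optimal coupling $P_I^\nu$ measurably in $\nu$.

### 2.2 Decompositions

**Definition 2.2** (Lossless decomposition). A *decomposition* is a random element $\nu$ of $\mathcal P$ with $\mathbb E\nu_s=\mu_s$ for all $s$. It is *lossless* if

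$$\mathsf{MOT}_I(\mu)=\mathbb E\,\mathsf{MOT}_I(\nu)\quad\text{for every instance }I.$$

The inequality "$\le$" always holds, since $\mathbb EP_I^\nu$ is a feasible coupling.

**Lemma 2.3** (Compactness). *The laws of decompositions form a weakly compact set. On this set, $\mathbb EG(\nu)$ is continuous whenever $G:\mathcal P\to\mathbb R$ is continuous and bounded by a polynomial in the $r$-th moments of $\nu$.*

*Proof.* A bound on the $(r+1)$-th moments defines a compact subset of $\mathcal P$, so Markov's inequality gives tightness. The condition $\mathbb E\nu_s=\mu_s$ is closed. By Jensen's inequality, $\mathbb E(\int|x|^rd\nu_s)^p\le\int|x|^{rp}d\mu_s$ for all $p\ge1$. Hence $G(\nu)$ is uniformly integrable. ∎

**Definition 2.4** (Gaussian-mixture structure). A tuple $\nu\in\mathcal P$ is *Gaussian for $\Gamma$* if there are polynomial maps $\varphi_s:\mathbb R^d\to\mathbb R^{d_s}$, with $d_s\ge0$, such that:

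- $\varphi_s$ pushes $\nu_s$ forward to the standard Gaussian;
- every cost $f$ has, on $\prod_i\operatorname{supp}\nu_{s_i}$, the form
$$f(x)=\sum_i a_i(x_i)+\sum_{i<j}\varphi_{s_i}(x_i)^{\top}A_{ij}\,\varphi_{s_j}(x_j).$$

The language has *Gaussian-mixture structure* if it has a lossless decomposition that is almost surely Gaussian for $\Gamma$.

### 2.3 Orthogonal expansions

A square-integrable function $g$ of independent coordinates $z^1,\dots,z^R$ has a unique orthogonal *Hoeffding expansion* $g=\sum_{A\subseteq[R]}g^A$. Here $g^A$ depends only on the coordinates in $A$ and has mean zero in each of them. We write

$$g^{\le D}=\sum_{|A|\le D}g^A,\qquad \Delta_\ell g=g-\mathbb E_{z^\ell}g,\qquad \operatorname{Inf}_\ell g=\mathbb E|\Delta_\ell g|^2.$$

These definitions apply to vector-valued $g$. Note that $\sum_\ell \operatorname{Inf}_\ell g^{\le D}\le D\,\mathbb E|g|^2$.

For $\nu\in\mathcal P$, let $b_s$ and $\Sigma_s$ be the mean and covariance of $\nu_s$, and let $y_s(x)=\Sigma_s^{-1/2}(x-b_s)$. Under $\bigotimes_i\nu_{s_i}$, the Hoeffding component $f_S$ of a cost $f$ is obtained by substituting $x_i-b_{s_i}$ for the arguments in $S$ and $b_{s_i}$ for the others. We write $f(b)$ for $f_\emptyset$. The pair components define matrices $B_{ij}$ and $K_{ij}$:

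$$f_{\{i,j\}}=(x_i-b_{s_i})^{\top}B_{ij}(x_j-b_{s_j}),\qquad K_{ij}=\Sigma_{s_i}^{1/2}B_{ij}\Sigma_{s_j}^{1/2}. \tag{2.2}$$

Both depend on $f$ and continuously on $\nu$. On the product of the supports, $f_{\{i,j\}}=y_{s_i}(x_i)^\top K_{ij}\,y_{s_j}(x_j)$.

### 2.4 Unique Games

A *unique game* with alphabet $[L]$ is a probability distribution on the edges $uv$ of a bipartite graph, with a permutation $\sigma_{uv}$ of $[L]$ on each edge. A labeling satisfies $uv$ if $\operatorname{lab}(v)=\sigma_{uv}(\operatorname{lab}(u))$. The value of the game is the largest satisfied weight. The problem $\mathsf{UG}(\gamma,L)$ is to distinguish value at least $1-\gamma$ from value at most $\gamma$.

A promise problem is *UG-hard* if, for some $\gamma>0$ and every $L$, the problem $\mathsf{UG}(\gamma,L)$ reduces to it in polynomial time. The Unique Games Conjecture [14] states that for every small $\gamma>0$ some $\mathsf{UG}(\gamma,L)$ is NP-hard. It implies that UG-hard problems are NP-hard.

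For $\alpha<\beta$, let $\mathsf{Gap}_\Gamma(\alpha,\beta)$ be the problem of distinguishing $\mathsf{MOT}_I(\mu)\le\alpha$ from $\mathsf{MOT}_I(\mu)\ge\beta$. We call $\Gamma$ *hard* if some such problem is UG-hard.

## 3 Rules

**Definition 3.1** (Rule). A *rule* $F$ consists of an integer $R$, a random seed $\omega$, and for each type $s$ a Markov kernel $F_{s,\omega}$ from $(\mathbb R^d)^R$ to $\mathbb R^d$. We require that on input $Z\sim\mu_s^{\otimes R}$, independent of $\omega$, the output has law $\mu_s$ after averaging over $\omega$. The *mean map* $m_s(z)$ is the mean of $F_{s,\omega}(z)$. It depends on $\omega$.

A rule acts on a coupling $P$ of typed variables as follows. Draw one seed and $R$ independent samples from $P$. Each variable then independently applies its kernel to its own $R$ values. The result $F(P)$ has the same marginals as $P$. By multilinearity, for a coupling $\pi$ of the arguments of $f$,

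$$\langle f,F(\pi)\rangle=\mathbb E f\big(m_{s_1}(Z_1),\dots,m_{s_r}(Z_r)\big),\qquad (Z_1,\dots,Z_r)\sim\pi^{\otimes R}. \tag{3.1}$$

**Definition 3.2** (Low influence). Take all expansions under $\mu_s^{\otimes R}$, and include $\omega$ in all outer expectations.

- A rule is *$\varepsilon$-spread* if each mean map can be written as $m'+m''$ with
$$\mathbb E|m''|^2\le\varepsilon,\qquad \sum_\ell\mathbb E|\Delta_\ell m'|^4\le\varepsilon.$$
- A sequence of rules $F_n$ is *flat* if its mean maps see each input only through a fixed finite partition of $\mathbb R^d$, and for each type
$$\lim_{D\to\infty}\sup_n\mathbb E|m-m^{\le D}|^2=0,\qquad \lim_{n\to\infty}\mathbb E\sum_\ell(\operatorname{Inf}_\ell m^{\le D})^2=0\ \text{ for every }D.$$

In a flat sequence, all sufficiently late rules are $\varepsilon$-spread. To see this, take $m'=m^{\le D}$ with $D$ large, and apply hypercontractivity to $g=\Delta_\ell m'$. It states that $\mathbb E|g|^4\le(9/p)^D(\mathbb E|g|^2)^2$ for functions of degree at most $D$, where $p$ is the least positive cell mass [20, Chapter 10].

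**Proposition 3.3** (Hardness or rules). *Let $(\lambda_a,f_a,\pi_a)_a$ be a finite list in which $\lambda$ is a probability vector, $f_a$ is a cost, and $\pi_a$ couples the marginals of its arguments. Let*

$$c=\sum_a\lambda_a\langle f_a,\pi_a\rangle<\alpha<\beta.$$

*If $\mathsf{Gap}_\Gamma(\alpha,\beta)$ is not UG-hard, then for every $\eta>0$ there is a flat sequence with $\sum_a\lambda_a\langle f_a,F_n(\pi_a)\rangle\le\beta+\eta$ for all $n$.*

*Proof.* **The reduction.** Fix a small $\delta>0$ and then large integers $M$ and $J$. For each type, partition $\mathbb R^d$ into finitely many cells of positive mass so that $\|X-\bar X\|_r\le\delta$. Here $X\sim\mu_s$, and $\bar X$ is the mean of the cell containing $X$. All moments of $\bar X$ are bounded by those of $X$.

Given a unique game, let $R=LM$ and index coordinates by $[L]\times[M]$. Each $\sigma=\sigma_{uv}$ acts on the first index, and acts on words by $(\sigma z)^{\sigma(\ell)}=z^\ell$. Create a variable $(v,s,z,j)$ of type $s$ for each right vertex $v$, type $s$, word $z$ of $R$ cells, and $j\in[J]$. The terms and their weights are given by the following experiment.

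1. Draw $a\sim\lambda$, a left vertex $u$ according to its edge weight, and $r$ independent edges $uv_1,\dots,uv_r$ at $u$.
2. Draw $(Z_1,\dots,Z_r)\sim\pi_a^{\otimes R}$. Independently resample each entry from its marginal with probability $\delta$. Let $z_1,\dots,z_r$ be the resulting words of cells.
3. Draw independent uniform $j_1,\dots,j_r\in[J]$, and apply $f_a$ to the variables $(v_i,s_i,\sigma_{uv_i}z_i,j_i)$.

Terms with a repeated variable have total weight at most $r^2/J$. Delete them, renormalize, and round the weights to rationals. By (2.1), we can make this change the cost of every coupling by at most $\min\{\eta,(\alpha-c)/2\}$. We analyze the experiment before this change. For fixed $L$, the construction takes polynomial time.

**Completeness.** Suppose a labeling satisfies weight $1-\gamma$. Draw a single uniform $t\in[M]$, and give the variable $(v,s,z,j)$ the provisional value

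$$Y(v,s,z,j)=\text{the mean of the cell }z^{(\operatorname{lab}(v),t)}.$$

With probability at least $1-r(\gamma+\delta)$, the $r$ queried values are the cell means of $Z_1^\ell,\dots,Z_r^\ell$ for $\ell=(\operatorname{lab}(u),t)$. By (2.1) and Cauchy–Schwarz, $Y$ costs at most $c+C\sqrt{\gamma+\delta}$.

The law of each provisional value is an empirical measure of $M$ cell means. Transport it $W_r$-optimally to $\mu_s$, separately for each variable. This gives a coupling $X$ with exactly the required marginals. The word of a queried variable has independent entries, each with the cell distribution of $\mu_s$. By the law of large numbers, for large $M$ we therefore have $\|X-Y\|_r\le2\delta$ at each queried position. Hence $X$ costs at most $c+C\sqrt{\gamma+\delta}$. We choose $\delta$ so that this is below $(c+\alpha)/2$ for all small $\gamma$.

**Soundness.** The gap problem is not UG-hard, so the reduction must fail. Thus for every small $\gamma$ there is a game of value at most $\gamma$ whose experiment admits a coupling $X$ of cost at most $\beta+\eta$.

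Define a rule with seed $\omega=(u,X)$. On input $Z$, it resamples entries as in step 2 to obtain a word $z$. It then draws an edge $uv$ at $u$ and an index $j$, and outputs $X(v,s,\sigma_{uv}z,j)$. The output has law $\mu_s$, because the chosen variable is independent of $X$. By construction, $\sum_a\lambda_a\langle f_a,F(\pi_a)\rangle$ equals the cost of $X$.

It remains to prove flatness as $\gamma\to0$. Fix a type $s$, and put

$$g_v(z)=\frac1J\sum_jX(v,s,z,j),\qquad g_u(z)=\mathbb E_{v\mid u}\,g_v(\sigma_{uv}z).$$

The mean map has components $m^A=(1-\delta)^{|A|}g_u^A$. Hence $\mathbb E|m-m^{\le D}|^2\le C(1-\delta)^{2D}$, which is the first condition.

For any vertex $w$, let $I_w(\ell)=\operatorname{Inf}_\ell g_w^{\le D}$. By convexity,

$$\sum_\ell(\operatorname{Inf}_\ell m^{\le D})^2\le\sum_\ell I_u(\ell)^2\le\mathbb E_{v\mid u}\sum_\ell I_u(\ell)\,I_v(\sigma_{uv}\ell). \tag{3.2}$$

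Fix $X$ and $H>0$. Independently, let each vertex with $\|g_w\|_2^2\le H$ pick $\ell$ with probability $I_w(\ell)/(DH)$ and take the first index of $\ell$ as its label. Complete the labeling arbitrarily. Since the game has value at most $\gamma$, edges between two such vertices contribute at most $(DH)^2\gamma$ to the average of the right side of (3.2).

Any other edge contributes at most

$$D^2\|g_u\|_2^2\|g_v\|_2^2\,\frac{\|g_u\|_2^2+\|g_v\|_2^2}{H}.$$

Its expectation over $X$ is at most $CD^2/H$, because $\mathbb E\|g_w\|_2^6\le\int|x|^6d\mu_s$. Taking $H=\gamma^{-1/3}$ bounds the expectation of (3.2) by $CD^2\gamma^{1/3}$. This gives the second condition. ∎

**Corollary 3.4** (One rule for many couplings). *Suppose $\Gamma$ is not hard. For every finite list $(f_a,\pi_a)_a$ and every $\varepsilon>0$, some $\varepsilon$-spread rule satisfies $\langle f_a,F(\pi_a)\rangle\le\langle f_a,\pi_a\rangle+\varepsilon$ for all $a$.*

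*Proof.* A random choice between two $\varepsilon$-spread rules is $\varepsilon$-spread, after padding them to a common $R$. So the vectors $(\langle f_a,F(\pi_a)-\pi_a\rangle)_a$ produced by such rules form a convex set.

Suppose this set misses the open orthant $\{v:v_a<\varepsilon\ \forall a\}$. Separation gives a probability vector $\lambda$ with $\lambda\cdot v\ge\varepsilon$ on the set. This contradicts Proposition 3.3 with $\alpha=c+\varepsilon/4$, $\beta=c+\varepsilon/2$ and $\eta=\varepsilon/4$. ∎

## 4 From rules to Gaussians

**Theorem 4.1** (Dichotomy). *Let $\Gamma$ be any language.*

1. *If $\Gamma$ has Gaussian-mixture structure, then $\mathsf{MOT}_I(\mu)$ is within $\varepsilon$ of a weighted sum of the values of $\operatorname{poly}(1/\varepsilon)$ SDPs of dimension $O(k)$. These are built from $I$ and a table that depends only on $\Gamma$ and $\varepsilon$. In particular, for every fixed $\varepsilon>0$ the value can be approximated within $\varepsilon$ in polynomial time.*
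2. *Otherwise there are $\alpha<\beta$ such that $\mathsf{Gap}_\Gamma(\alpha,\beta)$ is UG-hard.*

**Interpretation.** The second part rules out every algorithm, under the Unique Games Conjecture and $\mathsf P\neq\mathsf{NP}$. So if any method approximates MOT arbitrarily well for a language, then conditioning followed by semidefinite programming does too.

We prove the first part in §4.1. In §4.2 we study the effect of a rule on a decomposition, and in §4.3 we deduce the second part.

### 4.1 Algorithm

Let $\nu$ be Gaussian for $\Gamma$. We claim that

$$\mathsf{MOT}_I(\nu)=\min_{\Xi\succeq0,\ \Xi_{ii}=I_d}\ \sum_ew_e\Big(f_e(b)+\sum_{i<j}\langle K^e_{ij},\Xi_{e_ie_j}\rangle\Big). \tag{4.1}$$

Here $\Xi$ is a $k\times k$ array of $d\times d$ blocks, $e_i$ is the $i$-th variable of the term $e$, and $K^e_{ij}$ is the matrix (2.2) for $f_e$.

The Hoeffding components of order at least $3$ vanish on the supports. So the cost of any coupling equals the objective evaluated at the covariance matrix of its vectors $y_s(X_i)$. That matrix has diagonal blocks at most $I_d$, and raising them to $I_d$ keeps it positive semidefinite. This proves "$\ge$".

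Conversely, let $\Xi$ be feasible and draw $(G_i)_i\sim N(0,\Xi)$. The matrix $E_s=\int\varphi_sy_s^\top d\nu_s$ is a contraction, and uniqueness of the Hoeffding expansion gives $K_{ij}=E_{s_i}^\top A_{ij}E_{s_j}$. For a variable $i$ of type $s$, add independent Gaussian noise to $E_sG_i$ to make it a standard Gaussian. Then draw $X_i$ from $\nu_s$, conditioned on $\varphi_s(X_i)$ taking that value. The cost of this coupling is the objective at $\Xi$, which proves (4.1).

The right side of (4.1) depends on $\nu$ only through the finite-dimensional vector $p(\nu)=(f(b),K_{ij})_{f,i,j}$. It is $C$-Lipschitz in this vector, uniformly in $I$, because the blocks of $\Xi$ are contractions and the weights sum to $1$.

For a decomposition $\nu$, the vector $p(\nu)$ has bounded second moment. Round it to a grid of mesh $\Theta(\varepsilon)$ in a ball of radius $O(1/\varepsilon)$, and let the table record its rounded law. If $\nu$ is lossless and almost surely Gaussian for $\Gamma$, averaging (4.1) over the table gives $\mathsf{MOT}_I(\mu)$ within $\varepsilon$. This proves the first part of Theorem 4.1.

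### 4.2 Applying a rule to a decomposition

Let $\mathcal K$ be the set of laws of lossless decompositions. It contains the constant decomposition $\nu\equiv\mu$, and it is compact by Lemma 2.3. Define two continuous potentials:

$$\Phi(\nu)=\sum_f\mathbb Ef(b),\qquad \Psi(\nu)=\sum_f\sum_{i<j}\mathbb E\|K_{ij}\|_*.$$

The first is the cost of conditionally independent couplings. The second measures how quickly weak correlations can reduce that cost. Let $\mathcal K_1\subseteq\mathcal K$ be the nonempty compact set of minimizers of $\Phi$.

**Lemma 4.2** (One step). *Suppose $\Gamma$ is not hard, and let $\nu\in\mathcal K_1$.*

*(a) Almost surely, $f_S=0$ on $\prod_i\operatorname{supp}\nu_{s_i}$ for every cost $f$ and every $S$ with $|S|\ge3$.*

*Moreover, there are $\nu'\in\mathcal K_1$ and random matrices $\Lambda_s$, defined jointly with $\nu'$, such that $0\preceq\Lambda_s\preceq\Sigma'_s$ and the following hold. Primes on $b,\Sigma,B,K$ refer to $\nu'$.*

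*(b) For every cost and all $i<j$,*
$$\mathbb E\big\|\Lambda_{s_i}^{1/2}B'_{ij}\Lambda_{s_j}^{1/2}\big\|_*\ge\mathbb E\|K_{ij}\|_*.$$

*(c) Almost surely, for all $s$ and all $h\in\mathbb R^d$,*
$$\Big|\int e^{\mathrm i h\cdot(x-b'_s)}d\nu'_s(x)-e^{-h^\top\Lambda_sh/2}\Big|\le\big(h^\top(\Sigma'_s-\Lambda_s)h\big)^{1/2}.$$

*Proof.* **Step 1: perturbations.** Fix a cost $f$ and a set $S\subseteq[r]$ with $|S|\ge2$. Call a bounded measurable function $\kappa_\nu((x_i)_{i\in S})$ *admissible* if, for every $\nu$:

- it has mean zero in each variable $x_i$ under $\nu_{s_i}$;
- if $|S|=2$, it has norm at most $1$ as a bilinear form on the two $L^2$ spaces;
- if $|S|\ge3$, it has $L^2$ norm at most $1$.

For small $\theta\ge0$, the measure $\pi_{\theta\kappa}=\mathbb E\big[(1+\theta\kappa_\nu)\bigotimes_i\nu_{s_i}\big]$ couples the marginals $\mu_{s_i}$, and

$$\langle f,\pi_{\theta\kappa}\rangle=\mathbb Ef(b)+\theta\,\mathbb E\!\int f_S\,\kappa_\nu. \tag{4.2}$$

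Unmarked integrals are taken against $\bigotimes_i\nu_{s_i}$. We use countably many admissible functions, chosen as follows.

For $|S|\ge3$, let $\kappa_\nu$ be the top Hoeffding component of $-\operatorname{sign}f_S$. Then $\int f_S\kappa_\nu=-\int|f_S|$.

For $S=\{i,j\}$, let $O=K_{ij}(K_{ij}^\top K_{ij})^{-1/2}$. This is a contraction with $\langle K_{ij},O\rangle=\|K_{ij}\|_*$. For $N\in\mathbb N$, let $y_s^N$ be $y_s\mathbf 1\{|y_s|\le N\}$ minus its mean. Its covariance is at most $I_d$, so

$$\kappa^N_\nu=-y^N_{s_i}(x_i)^\top O\,y^N_{s_j}(x_j)$$

is admissible. The integral $\int f_S\kappa_\nu^N$ is bounded in absolute value by $\|K_{ij}\|_*$ and tends to $-\|K_{ij}\|_*$. Hence

$$\lim_{N\to\infty}\mathbb E\!\int f_S\,\kappa_\nu^N=-\mathbb E\|K_{ij}\|_*. \tag{4.3}$$

**Step 2: the new decomposition.** Enumerate the following countable family of pairs:

- all $(f,\pi_{\theta\kappa})$ from Step 1, with small rational $\theta\in[0,1]$;
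- for each instance $I$ and term $e$, the cost $f_e$ together with the marginal of $\mathbb EP_I^\nu$ on $e$.

By Corollary 3.4, there is a $(1/n)$-spread rule $F_n$ that raises the cost of each of the first $n$ pairs by at most $1/n$. We mostly suppress the index $n$.

Let $\xi=(\omega,\nu^1,\dots,\nu^R)$, where the $\nu^\ell$ are independent copies of $\nu$. Given $\xi$, let $\hat\nu_s$ be the law of the output $X$ of $F_{s,\omega}$ on input $Z\sim\bigotimes_\ell\nu_s^\ell$. Unconditionally, $Z$ has law $\mu_s^{\otimes R}$ and is independent of $\omega$. So $\hat\nu$ is a decomposition. Denote its statistics by $\hat b,\hat\Sigma,\hat B$.

For the rest of the proof, Hoeffding components $m_s^A$ and $L^2$ norms $\|\cdot\|$ are taken conditionally on $\xi$. Thus $m_s^\emptyset=\hat b_s$. Write $m_s^\ell$ for $m_s^{\{\ell\}}$, and let

$$Y_s=\sum_\ell m_s^\ell(Z^\ell),\qquad\hat\Lambda_s=\operatorname{Cov}(Y_s\mid\xi).$$

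The vector $Y_s$ is the linear part of the output. The remainder $X-\hat b_s-Y_s$ is orthogonal to $Y_s$, so it has covariance $\hat\Sigma_s-\hat\Lambda_s\succeq0$. The pairs $(\hat\nu,\hat\Lambda)$ are therefore tight. Pass to a subsequence along which they converge in law to some $(\nu',\Lambda)$. Then $0\preceq\Lambda_s\preceq\Sigma'_s$.

We check that $\nu'\in\mathcal K_1$. Apply $F_n$ to $\mathbb EP_I^\nu$, drawing the $\ell$-th sample from $P_I^{\nu^\ell}$. Given $\xi$, the output is a coupling with marginals $\hat\nu$. Hence, for large $n$,

$$\mathbb E\,\mathsf{MOT}_I(\hat\nu)\le\mathbb E\,\mathsf{MOT}_I(\nu)+\tfrac1n=\mathsf{MOT}_I(\mu)+\tfrac1n.$$

By Lemma 2.3, $\nu'$ is lossless. The pairs with $\theta=0$ give $\mathbb Ef(\hat b)\le\mathbb Ef(b)+1/n$ for large $n$, and so $\mathbb Ef(b')\le\mathbb Ef(b)$ for every cost. Since $\nu$ minimizes $\Phi$, we conclude that $\nu'\in\mathcal K_1$ and

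$$\mathbb Ef(\hat b)\longrightarrow\mathbb Ef(b)\quad\text{for every cost }f. \tag{4.4}$$

**Step 3: the first-order response.** Apply $F_n$ to $\pi_{\theta\kappa}$. Given $\xi$, the inputs have density $\prod_\ell(1+\theta\kappa_\ell)$ with respect to the law under which all entries are independent, where $\kappa_\ell=\kappa_{\nu^\ell}((Z_i^\ell)_{i\in S})$. Let $\mathbb E_\xi$ denote expectation under that independent law. Expanding the density in (3.1) gives

$$\langle f,F_n(\pi_{\theta\kappa})\rangle=\mathbb Ef(\hat b)+\sum_{A\ne\emptyset}\theta^{|A|}\,\mathbb Eq_A,\qquad q_A=\mathbb E_\xi\Big[f\big((m_{s_i}(Z_i))_i\big)\prod_{\ell\in A}\kappa_\ell\Big].$$

In $q_A$, we may replace $m_{s_i}$ by $\hat b_{s_i}$ for $i\notin S$. For $i\in S$, we may replace it by $m_{s_i}^A$, because as a function of $Z_i$ the product $\prod_{\ell\in A}\kappa_\ell$ depends only on the coordinates in $A$ and has mean zero in each.

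Both norms in the definition of admissibility are multiplicative under tensor products. Expanding $f$ in coordinates therefore gives

$$|q_A|\le C\prod_{i\notin S}|\hat b_{s_i}|\prod_{i\in S}\|m^A_{s_i}\|. \tag{4.5}$$

Let $\rho^2=\max_s\int|x|^2d\hat\nu_s$. All moments of $\rho$ are bounded uniformly in $n$, and $\sum_A\|m_s^A\|^2\le\rho^2$. Cauchy–Schwarz on two of the factors in (4.5) gives $\sum_{A\neq\emptyset}|q_A|\le C\rho^r$. So the terms with $|A|\ge2$ contribute at most $C\theta^2$ in absolute value, uniformly in $n$.

For large $n$, the rule raises the cost (4.2) by at most $1/n$. Cancel the constant terms using (4.4), divide by $\theta$, and let first $n\to\infty$ and then $\theta\to0$. We obtain

$$\limsup_n\ \mathbb E\sum_\ell q_{\{\ell\}}\ \le\ \mathbb E\!\int f_S\,\kappa_\nu. \tag{4.6}$$

**Step 4: proof of (a).** Split $m_s=m'+m''$ as in Definition 3.2. The function $m'-\Delta_\ell m'$ does not depend on $Z^\ell$, and the coordinates of $Z$ are independent given $\xi$. Therefore

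$$(m')^\ell=\mathbb E[\Delta_\ell m'\mid\xi,Z^\ell]-\mathbb E[\Delta_\ell m'\mid\xi].$$

It follows that

$$\sum_\ell\mathbb E|(m')^\ell|^4\le\frac{16}n,\qquad\sum_\ell\mathbb E|(m'')^\ell|^2\le\frac1n. \tag{4.7}$$

In particular, $\mathbb E\max_\ell\|m_s^\ell\|^2\to0$. For $|S|\ge3$, (4.5) gives

$$\Big|\sum_\ell q_{\{\ell\}}\Big|\le C\rho^{r-1}\max_{s,\ell}\|m_s^\ell\|,$$

and the expectation of the right side tends to zero. Then (4.6) reads $0\le-\mathbb E\int|f_S|$. Since $f_S$ is continuous, this proves (a).

**Step 5: proof of (b).** For $S=\{i,j\}$, we have $\sum_\ell q_{\{\ell\}}=\langle\hat B_{ij},W\rangle$, where

$$W=\sum_\ell\mathbb E_\xi\big[m^\ell_{s_i}(Z_i^\ell)\,m^\ell_{s_j}(Z_j^\ell)^\top\kappa_\ell\big].$$

Admissibility and Cauchy–Schwarz give, for all vectors $h$ and $\tilde h$,

$$|h^\top W\tilde h|\le(h^\top\hat\Lambda_{s_i}h)^{1/2}(\tilde h^\top\hat\Lambda_{s_j}\tilde h)^{1/2}.$$

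Thus $W=\hat\Lambda_{s_i}^{1/2}U\hat\Lambda_{s_j}^{1/2}$ for a contraction $U$, and

$$\sum_\ell q_{\{\ell\}}\ge-\big\|\hat\Lambda_{s_i}^{1/2}\hat B_{ij}\hat\Lambda_{s_j}^{1/2}\big\|_*.$$

This norm is continuous in $(\hat\nu,\hat\Lambda)$ and is at most $C\rho^r$, so its expectation converges. Now (4.6) and (4.3) give (b).

**Step 6: proof of (c).** Fix $s$ and $h$. By the covariance of the remainder computed in Step 2,

$$\big|\mathbb E_\xi e^{\mathrm ih\cdot(X-\hat b_s)}-\mathbb E_\xi e^{\mathrm ih\cdot Y_s}\big|\le\big(h^\top(\hat\Sigma_s-\hat\Lambda_s)h\big)^{1/2}.$$

Write $Y_s=Y'+Y''$ according to $m_s=m'+m''$. Given $\xi$, the variable $h\cdot Y'$ is a sum of independent centered terms. By Lindeberg replacement, $\mathbb E_\xi e^{\mathrm ih\cdot Y'}$ differs from $e^{-\|h\cdot Y'\|^2/2}$ by at most $C|h|^3\sum_\ell\mathbb E_\xi|(m')^\ell|^3$. By (4.7) and Cauchy–Schwarz, the expectation of this error tends to zero.

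Passing from $Y'$ to $Y_s$ changes each of the two compared quantities by at most $|h|\,\|Y''\|$, and the expectation of this also tends to zero. Hence

$$\mathbb E\,\big|\mathbb E_\xi e^{\mathrm ih\cdot Y_s}-e^{-h^\top\hat\Lambda_sh/2}\big|\longrightarrow0.$$

The amount by which $(\hat\nu,\hat\Lambda)$ violates the inequality in (c) is thus a bounded continuous function whose expectation tends to zero. So the limit satisfies (c) almost surely for this $h$. Taking all rational $h$ and using continuity finishes the proof. ∎

### 4.3 Proof of Theorem 4.1

It remains to show that a language that is not hard has Gaussian-mixture structure. Choose $\nu\in\mathcal K_1$ maximizing $\Psi$, and take $(\nu',\Lambda)$ from Lemma 4.2. The decomposition $\nu'$ is lossless. We show that it is almost surely Gaussian for $\Gamma$.

Fix a cost and a pair $i<j$. Take a singular value decomposition $K'_{ij}=\sum_a\tau_a\,p_a\tilde p_a^\top$ with all $\tau_a>0$, and put

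$$h_a=(\Sigma'_{s_i})^{-1/2}p_a,\qquad\tilde h_a=(\Sigma'_{s_j})^{-1/2}\tilde p_a.$$

Then $h_a^\top\Sigma'_{s_i}h_a=\tilde h_a^\top\Sigma'_{s_j}\tilde h_a=1$. Since the range of $\Lambda_s$ lies in that of $\Sigma'_s$,

$$\Lambda_{s_i}^{1/2}B'_{ij}\Lambda_{s_j}^{1/2}=\sum_a\tau_a\,(\Lambda_{s_i}^{1/2}h_a)(\Lambda_{s_j}^{1/2}\tilde h_a)^\top.$$

Consequently,

$$\big\|\Lambda_{s_i}^{1/2}B'_{ij}\Lambda_{s_j}^{1/2}\big\|_*\le\sum_a\tau_a\,(h_a^\top\Lambda_{s_i}h_a)^{1/2}(\tilde h_a^\top\Lambda_{s_j}\tilde h_a)^{1/2}\le\sum_a\tau_a=\|K'_{ij}\|_*. \tag{4.8}$$

Take expectations and sum over all costs and pairs. The left side becomes at least $\Psi(\nu)$, by Lemma 4.2(b). The right side becomes $\Psi(\nu')$, which is at most $\Psi(\nu)$ by the choice of $\nu$. So equality holds throughout (4.8) almost surely. Writing $V_s=\ker(\Sigma'_s-\Lambda_s)$, this forces $h_a\in V_{s_i}$ and $\tilde h_a\in V_{s_j}$ for all $a$.

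By Lemma 4.2(c), the functions $x\mapsto h\cdot(x-b'_s)$ with $h\in V_s$ are jointly Gaussian and centered under $\nu'_s$. Let the coordinates of $\varphi_s$ be an orthonormal basis of their span in $L^2(\nu'_s)$. On the product of the supports,

$$f_{\{i,j\}}=\sum_a\tau_a\,\big(h_a\cdot(x_i-b'_{s_i})\big)\big(\tilde h_a\cdot(x_j-b'_{s_j})\big),$$

which is bilinear in $\varphi_{s_i}(x_i)$ and $\varphi_{s_j}(x_j)$. Finally, since $\nu'\in\mathcal K_1$, Lemma 4.2(a) applied to $\nu'$ removes all components of order at least $3$. Every cost therefore has the form required by Definition 2.4. ∎

## 5 Application: bounded and discrete marginals

**Definition 5.1** (Universal coupling). A *universal coupling* for $\Gamma$ is a random tuple $(X_s)_s$ with $X_s\sim\mu_s$ such that $\mathbb Ef(X_{s_1},\dots,X_{s_r})=\mathsf{MOT}_f(\mu)$ for every cost $f$.

Given a universal coupling, setting every variable of type $s$ equal to $X_s$ optimizes all terms at once. Hence

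$$\mathsf{MOT}_I(\mu)=\sum_ew_e\,\mathsf{MOT}_{f_e}(\mu). \tag{5.1}$$

For finitely supported marginals, the existence of a universal coupling is a finite linear feasibility problem.

**Theorem 5.2** (Bounded marginals). *A language whose marginals have bounded support has Gaussian-mixture structure if and only if it has a universal coupling. If it has none, it is hard.*

*Proof.* A universal coupling gives the lossless decomposition $\nu_s=\delta_{X_s}$, which is Gaussian for $\Gamma$ with $d_s=0$.

Conversely, let $\nu$ be a decomposition as in Definition 2.4. A polynomial is bounded on a bounded set, so every $d_s$ is zero. Each cost is then a sum of one-variable functions on the product of the supports, and all its couplings have the same conditional cost. Draw $\nu$, and then draw one $X_s\sim\nu_s$ for each type. We obtain

$$\mathbb Ef(X_{s_1},\dots,X_{s_r})=\mathbb E\,\mathsf{MOT}_f(\nu)=\mathsf{MOT}_f(\mu).$$

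The last assertion follows from Theorem 4.1. ∎

This extends to the regime of [1], in which the support size $n$ grows with the input.

**Corollary 5.3** (Growing support). *Fix $r$, and let $\Gamma$ be any family, possibly infinite, of typed $r$-ary costs over finitely supported marginals, given by rational tables. Either (5.1) holds for every instance, and the MOT value can be computed exactly in polynomial time, or some finite subfamily is hard.*

*Proof.* Each instance uses only a finite subfamily. If no finite subfamily is hard, Theorem 5.2 gives (5.1). Each local optimum is a linear program with at most $n^r$ variables. ∎

### 5.1 Application vignette: repulsive costs

Several hardness results in [2] suggest that repulsion is what makes MOT difficult. For arbitrary interaction graphs, Theorem 5.2 makes this precise.

With a single bounded marginal, the only candidate for a universal coupling sets all variables equal. A polynomial local cost is therefore hard as soon as *any* coupling is cheaper than the diagonal one. This holds separately for each such marginal, and in particular for the uniform distribution on a finite set, a cube or a sphere.

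## 6 Application: quadratic costs

A *Gaussian scale mixture* is the law of $\sigma G$, where $G\sim N(0,1)$ and $\sigma\ge0$ is independent of $G$.

**Theorem 6.1** (Quadratic costs). *Assume that all moments are finite.*

*(a) The language with one marginal $\mu$ on $\mathbb R^d$ and the cost $-|x-y|^2$ has Gaussian-mixture structure if and only if $\mu$ is a mixture of possibly degenerate Gaussians with a common mean.*

*(b) The language with marginals $(\mu_s)_s$ on $\mathbb R$ and the costs $\pm xy$ on all pairs of types has Gaussian-mixture structure if and only if all $\mu_s$ are affine images of one Gaussian scale mixture.*

*In all other cases, these languages are hard.*

*Proof.* One-variable terms do not affect Definition 2.4. So we may center the marginals, and use the cost $x\cdot y$ in (a).

(a) Let $\nu$ be a decomposition as in Definition 2.4. Subtract the representation of $x\cdot y$ at two points $y,\tilde y\in\operatorname{supp}\nu$. This shows that $x\cdot(y-\tilde y)$ is an affine function of $\varphi(x)$ on the support. Such differences span the directions of the affine hull of the support, so $\nu=N(b,\Sigma)$.

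Let $I$ be the complete graph on $k$ variables with equal weights. The independent coupling gives $\mathsf{MOT}_I(\mu)\le0$. Under any coupling of $\nu$ we have $\mathbb E|\sum_iX_i|^2\ge k^2|b|^2$, and hence

$$\mathsf{MOT}_I(\nu)\ge|b|^2-\frac{\operatorname{tr}\Sigma}{k-1}.$$

Losslessness and $k\to\infty$ give $b=0$ almost surely.

Conversely, suppose $\mu=\mathbb E\,N(0,\Sigma)$. For any coupling, the matrix $(\mathbb EX_i\cdot X_j)_{ij}$ equals $(\mathbb E\operatorname{tr}\Sigma)\,\Xi$ for a correlation matrix $\Xi$. The vectors $\Sigma^{1/2}G_i$, with $(G_i)_i\sim N(0,\Xi\otimes I_d)$ independent of $\Sigma$, produce the same matrix. So this decomposition is lossless, and it is Gaussian for the language.

(b) Let $\nu$ be as in Definition 2.4. The argument for (a) gives $\nu_s=N(0,\sigma_s^2)$ for every type. Losslessness for the single term $-xy$ shows that $(\sigma_sG,\sigma_tG)$ is an optimal coupling of $\mu_s$ and $\mu_t$. Its support is therefore a monotone subset of the plane.

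A monotone set cannot contain two distinct lines through the origin, because their difference set is the whole plane. Hence $(\sigma_s,\sigma_t)$ lies almost surely on a fixed ray. It follows that $\sigma_s=c_s\sigma$ for constants $c_s$ and a single random variable $\sigma$.

Conversely, suppose $\mu_s$ is the law of $c_s\sigma G$. The covariance matrix of any coupling is attained by $\sigma$ times an independent Gaussian vector whose coordinates of type $s$ have variance $c_s^2$. So conditioning on $\sigma$ is lossless. ∎

### 6.1 Application vignette: rank correlation matrices

A *Spearman matrix* is the correlation matrix of a random vector whose coordinates are uniform on $[0,1]$. Every correlation matrix is a Spearman matrix in dimension at most $9$ [7], and this fails from dimension $12$ on [28]. Theorem 6.1 shows that there is no efficient description in general.

**Corollary 6.2.** *Assume the Unique Games Conjecture and $\mathsf P\ne\mathsf{NP}$. No polynomial-time algorithm decides whether a rational matrix is a Spearman matrix.*

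*Proof.* In the coordinates above the diagonal, the Spearman matrices form a compact convex subset of $[-1,1]^{\binom k2}$. This set contains every signed unit vector: make one pair of variables equal or antithetic, and keep the rest independent. It therefore contains a ball of radius $1/k$ about the origin.

For such a body, a membership algorithm yields polynomial-time approximate linear optimization [11, §4.3]. That would approximate MOT with uniform marginals and costs $\pm xy$ to any accuracy. The uniform distribution is bounded and nondegenerate, so it is not an affine image of a Gaussian scale mixture. This contradicts Theorem 6.1(b). ∎

## 7 Application: optimal approximation

### 7.1 Setup

Fix a finite partition for each type, and call the collection $\mathcal Q$. Let $\iota(x)$ be the centered indicator vector of the cell containing $x$. The relaxation $\mathsf{SDP}_{\mathcal Q}(I)$ chooses, for each term $e$, a coupling $\pi_e$ of the cell distributions of its variables. It minimizes $\sum_ew_e\langle f_e,\pi_e\rangle$, with costs evaluated at cell means, subject to one consistency condition:

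> There are jointly Gaussian centered vectors $G_1,\dots,G_k$ such that, for every term $e$, the vector $(G_i)_{i\in e}$ has the same covariance as $(\iota(X_i))_{i\in e}$ under $\pi_e$.

This is an SDP of polynomial size. By (2.1), $\mathsf{SDP}_{\mathcal Q}(I)\le\mathsf{MOT}_I(\mu)+C\delta$ whenever $\|X-\bar X\|_r\le\delta$ for every type.

The consistency condition survives if each variable is passed independently through its own Markov kernel. Indeed, the new covariance matrix is a linear image of the old one plus a block-diagonal positive semidefinite matrix. In particular, we may refine the partitions, or round the cell masses to rationals with arbitrarily small error.

### 7.2 Optimality

**Theorem 7.1** (Optimal threshold). *If some instance satisfies $\mathsf{SDP}_{\mathcal Q}(I)<\alpha<\beta<\mathsf{MOT}_I(\mu)$, then $\mathsf{Gap}_\Gamma(\alpha,\beta)$ is UG-hard. Consequently, if $\mathsf{Gap}_\Gamma(\alpha,\beta)$ is not UG-hard, then for every $\varepsilon>0$ a fixed relaxation solves $\mathsf{Gap}_\Gamma(\alpha-\varepsilon,\beta+\varepsilon)$ in polynomial time.*

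We use the multidimensional invariance principle [12, 19] in the following form. Let $W^1,\dots,W^R$ be independent copies of a centered, finitely supported random vector, and let $G^1,\dots,G^R$ be independent centered Gaussians with the same covariance. Let $Q$ be a vector-valued polynomial of degree at most $D$ that is affine in each $W^\ell$. Suppose that $\mathbb E|Q(W)|^2\le H$ and that all influences are at most $\tau$. Then, for every smooth compactly supported $\psi$,

$$|\mathbb E\psi(Q(W))-\mathbb E\psi(Q(G))|=O(\sqrt\tau).$$

The implied constant depends only on $\psi$, $D$, $H$ and the law of $W^1$.

*Proof of Theorem 7.1.* Take an optimal solution of the relaxation. Lift each $\pi_e$ to a coupling of the true marginals by sampling independently inside the cells. By multilinearity, its cost is unchanged.

Suppose the gap problem is not UG-hard. Proposition 3.3, applied to $(w_e,f_e,\pi_e)_e$, gives a flat sequence whose costs are at most some $\beta'<\mathsf{MOT}_I(\mu)$. Refine $\mathcal Q$ so that the mean maps depend only on its cells. The lifted couplings still satisfy the consistency condition.

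Write $m_s^{\le D}$ as a polynomial that is affine in each vector $\iota(z^\ell)$. Draw the seed and $R$ independent copies of $(G_1,\dots,G_k)$. For a variable $i$ of type $s$, put

$$Y_i=m_s^{\le D}(G_i^1,\dots,G_i^R).$$

For fixed $D$, the largest influence tends to zero in probability over the seed, and the second moments are bounded in expectation. Let $D\to\infty$ sufficiently slowly with $n$. The invariance principle and flatness then show that, for every term $e$, the laws of

$$(Y_i)_{i\in e}\qquad\text{and}\qquad\big(m_{s_1}(Z_1),\dots,m_{s_r}(Z_r)\big),\quad Z\sim\pi_e^{\otimes R},$$

have the same weak limits along subsequences. The vectors $Y$ have bounded second moments, so along a subsequence they converge in law to some $Y^\infty$.

The mean maps have uniformly bounded moments of all orders. Hence (3.1) shows that $Y^\infty$ costs at most $\beta'$. Each $m_s(Z)$ is a conditional expectation of a variable with law $\mu_s$. So for every variable $i$ of type $s$ that occurs in a term, $Y_i^\infty$ is dominated by $\mu_s$ in the convex order.

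By Strassen's theorem [25], there is a kernel that turns $Y_i^\infty$ into $X_i\sim\mu_s$ with $\mathbb E[X_i\mid Y_i^\infty]=Y_i^\infty$. Apply these kernels independently. By multilinearity, the result is a feasible coupling of cost at most $\beta'$. This contradicts $\beta'<\mathsf{MOT}_I(\mu)$.

For the second assertion, choose $\mathcal Q$ with $C\delta\le\varepsilon/2$. If $\mathsf{MOT}_I(\mu)\le\alpha-\varepsilon$, the relaxation has value at most $\alpha-\varepsilon/2$. If $\mathsf{MOT}_I(\mu)\ge\beta+\varepsilon$, it has value at least $\alpha$ by the first assertion. Solving it to accuracy $\varepsilon/5$ separates the two cases. ∎

## 8 Discussion

For polynomial local costs on arbitrary graphs, we have shown that MOT either splits into Gaussian quadratic problems or is UG-hard to approximate. For bounded marginals, only the degenerate splitting into point masses remains. Beyond that case, efficient algorithms for discrete local costs must therefore use something about how the terms are arranged, such as the bounded treewidth exploited in [1].

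Three questions remain open. First, our reduction starts from Unique Games, and we do not know a direct NP-hardness proof for every hard language. Second, Step 3 of Lemma 4.2 uses that each cost has finite rank, so general continuous costs are not covered. Third, for unbounded marginals, losslessness is a condition on all instances. Theorem 6.1 makes it explicit for two quadratic languages, but we have no finite test for it in general.
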